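\documentclass[12pt]{amsart}
\usepackage[centering,scale=0.75]{geometry}
\usepackage{amssymb,mathrsfs}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\bfM{\mathbf{M}}
\def\bfN{\mathbf{N}}
\def\bfL{\mathbf{L}}
\def\bfB{\mathbf{B}}
\def\bbD{\mathbb{D}}
\def\bbF{\mathbb{F}}
\def\bbL{\mathbb{L}}
\def\calE{\mathcal{E}}
\def\calP{\mathcal{P}}
\def\calW{\mathcal{W}}
\def\scrA{\mathscr{A}}
\def\scrC{\mathscr{C}}
\def\Weyl{\mathsf{W}}
\def\ft{\mathfrak{t}}
\def\so{\mathfrak{so}}
\def\hS{\widehat{S}}
\def\hQ{\widehat{Q}}
\def\half{\tfrac12}
\def\Eu{\operatorname{Eu}}
\def\Nm{\operatorname{Nm}}
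\def\Ext{\operatorname{Ext}}
\def\Hom{\operatorname{Hom}}
\def\End{\operatorname{End}}
\def\Ind{\operatorname{Ind}}
\def\Av{\operatorname{Av}}
\def\tr{\operatorname{tr}}
\def\SO{\operatorname{SO}}
\def\Sp{\operatorname{Sp}}
\def\NH{\mathsf{NH}}

\begin{document}

\title[Gelfand--Tsetlin Multiplicities in Noncotangent Type]{Gelfand--Tsetlin Multiplicities for Coulomb Branches of Noncotangent Type and Orthogonal Lie Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Gelfand--Tsetlin modules over a quantized Coulomb branch of separated cotangent type are governed by a semisimple complex of equivariant modules over the Weyl algebra of the matter representation, provided that no matter weight is proportional to a root. The weight multiplicities of simple modules are then multiplicities in a decomposition theorem. This extends Webster's correspondence between Coulomb and Higgs branches beyond cotangent type. As an application, we give an algorithm of Kazhdan--Lusztig type for the weight multiplicities of all simple integral Gelfand--Tsetlin modules over $\mathfrak{so}_n$.
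\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The quantized Coulomb branch of a reductive group $G$ with matter $\bfN\oplus\bfN^*$, constructed by Braverman, Finkelberg and Nakajima \cite{BFN18}, contains a large commutative subalgebra $\Gamma$. A finitely generated module on which $\Gamma$ acts locally finitely is called a \emph{Gelfand--Tsetlin module}. A basic problem, stated for instance in the introduction of \cite{Web19}, asks for the dimensions of the generalized weight spaces of the simple ones. Webster solved it for these algebras \cite{Web16,Web19}. He identified the category of Gelfand--Tsetlin modules with modules over the Ext algebra of a semisimple complex on the Higgs side, so that the decomposition theorem computes the multiplicities. For $U(\mathfrak{gl}_n)$ this leads to an explicit algorithm \cite{KTWWY,SW20}.

The same problem for $U(\so_n)$ goes back to the formulas of Gelfand and Tsetlin \cite{GT50}. Generic modules were constructed by Mazorchuk \cite{Maz01} and Disch \cite{Dis23}. To our knowledge, no method comparable to Webster's was available for singular weights. The reason is that the relevant gauge theory is an orthosymplectic quiver \cite{GW09}, whose matter representation $\bfM$ has no $G$-invariant Lagrangian. There is then no space $\bfN$ to carry the sheaves, and no polynomial representation in which to compare the two sides.

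Classical Coulomb branches of noncotangent type were defined in \cite{BDFRT}. Shen, Su and Xiong \cite{SSX26} quantized them when $G=G_1\times G_2$ and $\bfM$ is of cotangent type for each factor separately. Their idea is to intersect two localized cotangent algebras, each of which imposes the regularity conditions in the directions of one factor. We use this idea to carry Webster's theorem over to noncotangent type, and to solve the multiplicity problem for $\so_n$ at all integral weights.

\subsection*{Coulomb branches and Weyl algebras}

Let $\scrA$ be the algebra of \cite{SSX26} at $\hbar=1$. We assume that no nonzero weight of $\bfM$ is proportional to a root, flavor weights being taken into account. This holds for every orthosymplectic quiver whose orthogonal spaces have even dimension.

Fix a weight $\nu$, and suppose that the centralizer $G_\Lambda$ of $\exp(2\pi\sqrt{-1}\nu)$ is connected. Let $\bfM_\Lambda\subset\bfM$ be the $(-1)$-eigenspace of this element, and let $\Weyl$ be its Weyl algebra. The weights that are positive on $\nu$ span a Lagrangian $L(\nu)\subset\bfM_\Lambda$. We put
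\[
\calP_\nu=\Ind_B^{G_\Lambda}\big(\Weyl/\Weyl L(\nu)\big).
\]
Our main result, Theorem~\ref{thm:main}, says that the $\calP_\nu$ are semisimple complexes and that their Ext algebra governs Gelfand--Tsetlin modules. Simple modules $\bbL(b)$ correspond to simple summands $b$, and
\[
\dim\bbL(b)_\nu=\frac1{|W_\nu|}\sum_j\,[\calP_\nu:b[j]],
\]
where $W_\nu$ is the stabilizer of $\nu$ in the Weyl group.

The Ext algebra and the Coulomb branch come with different signs, and we do not compare them by formulas. We prove that a short list of properties determines such an algebra uniquely (Theorem~\ref{thm:unique}), and we check the list on both sides. On the Coulomb side the check takes place in codimension one, where one of the two cotangent presentations always applies. The strategy is similar in spirit to the uniqueness arguments of Andersen, Jantzen and Soergel \cite{AJS}.

\subsection*{Orthogonal Lie algebras}

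The result applies to $U(\so_n)$ through the quiver $\SO(2)-\Sp(2)-\SO(4)-\Sp(4)-\cdots$. For integral weights we make it effective. Theorem~\ref{thm:alg} computes all the numbers $\dim\bbL(b)_\nu$, for regular and singular infinitesimal characters alike, by Gram--Schmidt orthogonalization with respect to one explicit bilinear form. The geometry of a single edge of this quiver is that of the oscillator bimodule, studied by Ma, Qiu, Yun and Zou \cite{MQYZ}.

We do not treat matter weights proportional to roots. Disconnected centralizers are handled only up to Clifford theory (Remark~\ref{rem:clifford}). For nonintegral weights of $\so_n$ we give the geometric formula but not an algorithm.

\subsection*{Organization of the paper}

In Section~\ref{sec:CB} we describe $\scrA$ by conditions along divisors. In Section~\ref{sec:chamber} we prove the uniqueness theorem and apply it to $\scrA$. In Section~\ref{sec:higgs} we compute the Ext algebra and prove the main theorem. Section~\ref{sec:so} contains the algorithm for $\so_n$. The identification of $U(\so_n)$ with a Coulomb branch is verified in Section~\ref{sec:veri}.

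\section{Coulomb branches of separated cotangent type}\label{sec:CB}

In this section, we put the construction of \cite{SSX26} in a form adapted to weight modules. Throughout, $\hbar=1$.

\subsection{Two presentations}

Let $G=G_1\times G_2$ be a connected complex reductive group, with maximal torus $T=T_1\times T_2$ and Weyl group $W=W_1\times W_2$. Let $\bfM$ be a symplectic representation of separated cotangent type. This means that for $i=1,2$ there is a Lagrangian $\bfN_i\subset\bfM$ stable under $G_i\times T_{3-i}$. We always assume that
\begin{equation}\label{eq:T}
\text{no nonzero weight of $\bfM$ is proportional to a root of $G$.}
\end{equation}
Put $S=\C[\ft]$, $Q=\C(\ft)$ and $\Gamma=S^W$. For a $T$-module $\bfN$ and $\lambda\in X_*(T)$, let
\[
\Eu_\bfN(\lambda)=\prod_{\xi}\ \prod_{j=1}^{-\langle\xi,\lambda\rangle}(\xi-j+\half),
\]
where $\xi$ runs over the weights of $\bfN$ with multiplicity.

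By \cite[\S3.1]{SSX26}, there is an algebra $\bbD_0\supset Q$ with an action of $W$ extending that on $Q$, and two families of elements $d^{(1)}_\lambda,d^{(2)}_\lambda$, with the following properties.
\begin{itemize}
\item[(D1)] Each family identifies $\bbD_0$ with $Q\rtimes X_*(T)$, where $d_\lambda f(t)=f(t+\lambda)d_\lambda$. For $w\in W_i$ we have $w(d^{(i)}_\lambda)=d^{(i)}_{w\lambda}$.
\item[(D2)] The element $r_\lambda:=\Eu_{\bfN_1}(\lambda)d^{(1)}_\lambda$ equals $\pm\Eu_{\bfN_2}(\lambda)d^{(2)}_\lambda$.
\end{itemize}
Hence $w(r_\lambda)=\pm r_{w\lambda}$ for all $w\in W$. Also $r_\lambda r_\mu\in S\,r_{\lambda+\mu}$ by \cite[\S4]{BFN18}.

Let $\bbD=\bbD_0\rtimes W$. We call the elements $r_\lambda w$ \emph{monomials}. Each monomial acts on $Q$ by conjugation, and on $\ft$ by $\nu\mapsto w\nu-\lambda$. Define the \emph{norm}
\[
\Nm(fr_\lambda w)=f^2\Eu_\bfM(\lambda)\in Q^\times/\C^\times .
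\]
The function $r_\lambda r_\mu r_{\lambda+\mu}^{-1}$ changes only by a sign if it is computed from $\bfN_1^*$ instead of $\bfN_1$. Since $\Eu_\bfM=\Eu_{\bfN_1}\Eu_{\bfN_1^*}$, it follows that
\begin{equation}\label{eq:norm}
\Nm(gh)=\Nm(g)\cdot g\big(\Nm(h)\big).
\end{equation}

Let $\alpha$ be a root of $G_i$ and $k\in\Z$. To the affine root hyperplane $H=\{\alpha=k\}$ we attach, using the $i$-th presentation,
\[
s_H=d^{(i)}_{-k\alpha^\vee}\,s_\alpha,\qquad \partial_H=(\alpha-k)^{-1}(1-s_H).
\]
Then $s_H^2=1$. By \eqref{eq:T}, no function $\Eu_{\bfN_i}(\lambda)$ vanishes identically on $H$.

\begin{lemma}\label{lem:conj}
For a monomial $g$ we have $gs_Hg^{-1}=u\,s_{gH}$, where $u\in Q$ restricts to $1$ on $gH$.
\end{lemma}

\begin{proof}
Say that $\alpha$ is a root of $G_1$. Conjugation by $d^{(1)}_\mu$ or by $W_1$ permutes the elements $s_H$ of this kind. Conjugation by a function $f$ invertible along $H$ multiplies $s_H$ by $f/s_H(f)$. It remains to treat $g=w\in W_2$.

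Put $\lambda=-k\alpha^\vee$. By (D2), $w$ fixes $r_\lambda$, so $u=\Eu_{\bfN_1}(\lambda)/\Eu_{w\bfN_1}(\lambda)$. The $G_1\times T_2$-module $w\bfN_1$ is obtained from $\bfN_1$ by replacing $\underline\bfN=\bfN_1/(\bfN_1\cap w\bfN_1)$ with its dual. For $t\in H$, the point $p=t+\lambda/2$ lies in $\ker\alpha$. A weight $\xi$ of $\underline\bfN$ with $\langle\xi,\lambda\rangle=-m<0$ contributes $\prod_c(\xi(p)+c)$, where $c=-\frac{m-1}2,\dots,\frac{m-1}2$. The weight $-s_\alpha\xi$ of the dual contributes the same product times $(-1)^m$. Hence $u|_H=(-1)^{kh}$, where $h$ is the sum of the positive eigenvalues of $\alpha^\vee$ on $\underline\bfN$.

Write $\bfM=\bigoplus_jV(j)\otimes U_j$ under the root $\mathrm{SL}_2$, where $V(j)$ has highest weight $j$. For even $j$, each copy of $V(j)$ contributes an even number to $h$. For odd $j$, the space $U_j$ is an orthogonal representation of the connected group $G_2$. So the Lagrangians of $U_j$ given by $\bfN_1$ and $w\bfN_1$ lie in the same family, and $V(j)$ has even multiplicity in $\underline\bfN$. Thus $h$ is even.
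\end{proof}

\subsection{Conditions along divisors}

For a prime divisor $H\subset\ft$, let $\mathcal O_H\subset Q$ be its local ring. Let $\mathfrak L_H\subset\bbD$ be the left $\mathcal O_H$-span of the monomials $g$, together with the elements $\partial_Hg$ if $H$ is an affine root hyperplane.

\begin{definition}\label{def:F}
Put $\bbF=\bigcap_H\mathfrak L_H$ and $\scrA=e\,\bbF e$, where $e=|W|^{-1}\sum_{w\in W}w$.
\end{definition}

Thus the coefficients of an element of $\bbF$ have only simple poles, along affine root hyperplanes. The residues along $H$ at $g$ and at the monomial proportional to $s_Hg$ are nonzero multiples of each other. Lemma~\ref{lem:conj} gives $g\mathfrak L_{g^{-1}H}\subset\mathfrak L_H$, and the Leibniz rule gives $\partial_H\mathfrak L_H\subset\mathfrak L_H$. So $\bbF$ is an algebra.

The algebra $\bbF$ contains the nil-Hecke algebra $\NH=\End_\Gamma(S)$, and $1\in\NH\,e\,\NH$. Hence $\bbF$ is Morita equivalent to $\scrA$, and an $\scrA$-module $X$ corresponds to $S\otimes_\Gamma X$.

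\begin{remark}
The algebra $\scrA$ is that of \cite[Definition 3.2]{SSX26} at $\hbar=1$. Indeed, the cotangent algebra of $(G_i\times T_{3-i},\bfN_i)$ is free over its Gelfand--Tsetlin subalgebra, so it is determined in codimension one. By \eqref{eq:T} and localization \cite[\S5]{BFN18}, it is abelian away from the root hyperplanes of $G_i$ and has no matter along them. This gives the residue conditions above, as in \cite{GKV,Kly26}. Inverting the polynomials on $\ft_{3-i}$ removes the conditions along the divisors pulled back from $\ft_{3-i}$. No divisor is pulled back from both $\ft_1$ and $\ft_2$, so the intersection of the two localizations imposes all the conditions.
\end{remark}

A flavor torus $F$ is included as follows. Treat $F$ as a central factor of $G$, and keep only those $r_\lambda$ for which $\lambda$ has no component in $X_*(F)$. We denote the resulting subalgebras by $\bbF^F$ and $\scrA^F$. Condition \eqref{eq:T} refers to the enlarged group.

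\subsection{Weight modules}

Fix a coset $\Lambda=\nu_0+X_*(T)\subset\ft$, and let $W_\Lambda$ be its stabilizer in $W$. Put
\[
\Phi_\Lambda=\{\text{roots }\alpha:\alpha(\Lambda)\subset\Z\},\qquad
\bfM_\Lambda=\bigoplus_{\xi(\Lambda)\subset\frac12+\Z}\bfM_\xi .
\]
Let $G_\Lambda$ be the centralizer of $\exp(2\pi\sqrt{-1}\nu_0)$. \emph{We assume that $G_\Lambda$ is connected}, so that $W_\Lambda$ is the Weyl group of $\Phi_\Lambda$. This is automatic if $[G,G]$ is simply connected. Fix a Borel subgroup $T\subset B\subset G_\Lambda$.

Let $\hS$ be the completion of $S$ at $0$, and let $\hQ$ be its fraction field. We identify the completion at any other point with $\hS$ by translation. For $\nu,\nu'\in\Lambda$, the monomials taking $\nu$ to $\nu'$ are
\[
g_w=r_{w\nu-\nu'}\,w\qquad(w\in W_\Lambda).
\]
In the completion at $\nu'$, the definition of $\Eu_\bfM$ gives
\begin{equation}\label{eq:locnorm}
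\Nm(g_w)=(\text{unit})\cdot\prod_{\xi(\nu')>0>\xi(w\nu)}\xi ,
\end{equation}
the product being over the weights of $\bfM_\Lambda$.

Let $\calW(\nu,\nu')$ be the set of sums $\sum_wc_wg_w$, with $c_w\in\hQ$, that satisfy the conditions of Definition~\ref{def:F} along all prime divisors of $\hS$. These are the morphism spaces of a category $\calW$ with object set $\Lambda$.

\begin{lemma}\label{lem:DFO}
Taking generalized weight spaces gives an equivalence from $\bbF$-modules that are locally finite over $S$, with weights in $W\Lambda$, to $\calW$-modules on which the maximal ideal of $\hS$ acts locally nilpotently.
\end{lemma}

\begin{proof}
By \cite[Theorem 17]{DFO}, this holds with $\varprojlim_j\bbF/(\mathfrak m_{\nu'}^j\bbF+\bbF\mathfrak m_\nu^j)$ in place of $\calW(\nu,\nu')$. Weights outside $\Lambda$ may be omitted, since the elements of $W$ are invertible in $\bbF$.

For a finite set $\Sigma$ of monomials, let $\bbF_\Sigma=\bbF\cap\bigoplus_{g\in\Sigma}Qg$. This is a finitely generated reflexive $S$-module, whose localization at $H$ is $\mathfrak L_H\cap\bigoplus_{g\in\Sigma}Qg$. Its completion at $\nu'$ is again reflexive, and splits into generalized eigenspaces for the right action of $S$. A residue condition along $H\ni\nu'$ involves two monomials that take the same point to $\nu'$. So the summand for $\nu$ is $\calW(\nu,\nu')$ as soon as $\Sigma$ contains all the $g_w$. Passing to the union over $\Sigma$ identifies the inverse limit with $\calW(\nu,\nu')$.
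\end{proof}

\section{Chamber categories}\label{sec:chamber}

In this section, we isolate the properties of $\calW$ that determine it.

\subsection{Definition}

Consider the arrangement in $\ft_{\mathbb R}$ formed by the \emph{root walls} $\ker\alpha$, for $\alpha\in\Phi_\Lambda$, and the \emph{matter walls} $\ker\xi$, for $\xi$ a weight of $\bfM_\Lambda$. By \eqref{eq:T}, no wall is of both kinds. For a matter wall $\mathsf h$, let $e_{\mathsf h}$ be the product, with multiplicity, of the weights that vanish on $\mathsf h$ and are positive on a chosen side of it. A chamber is \emph{dominant} if it lies in the dominant cone.

Let $C,C'$ be dominant and $w\in W_\Lambda$. A gallery from $C'$ to $wC$ can be folded into the dominant cone. Each step then either crosses a matter wall or is reflected in a simple root wall. A gallery is \emph{minimal} if, before folding, it crosses no wall twice.

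We consider categories $\calE$ whose objects are the dominant chambers, equipped with homomorphisms $\hS\to\calE(C,C)$. We require that $\calE(C,C')$ is torsion-free over $\hS$, and that
\[
\hQ\otimes_{\hS}\calE(C,C')=\bigoplus_{w\in W_\Lambda}D_w(C,C'),
\]
where $D_w$ is a line over $\hQ$ on which $gf=w(f)g$. Suppose that we are also given
\begin{itemize}
\item a morphism $\psi_{C'C}\in\calE\cap D_1(C,C')$ whenever $C,C'$ are adjacent along a matter wall;
\item an element $s_C\in D_{s_\alpha}(C,C)$ whenever a simple root wall $\ker\alpha$ supports a facet of $C$.
\end{itemize}
The root $\alpha$ is suppressed from the notation. Put $\partial_C=\alpha^{-1}(1-s_C)$. For a gallery $\gamma$ from $C'$ to $wC$, let $g_\gamma\in D_w(C,C')$ be the corresponding product of elements $\psi$ and $s$. Let $b_\gamma$ be the same product with $\partial$ in place of $s$.

\begin{definition}
We call $\calE$ a \emph{chamber category} if the following hold.
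\begin{itemize}
\item[(C1)] We have $s_C^2=1$ and $\partial_C\in\calE$. If $C,C'$ are adjacent along $\mathsf h$, then $\psi_{CC'}\psi_{C'C}\in\C^\times e_{\mathsf h}$.
\item[(C2)] For any choice of minimal galleries $\gamma_w$ from $C'$ to $wC$, the elements $b_{\gamma_w}$ form an $\hS$-basis of $\calE(C,C')$.
\item[(C3)] If $\gamma,\gamma'$ are minimal galleries with the same ends, then $g_\gamma\in\C^\times g_{\gamma'}$.
\end{itemize}
\end{definition}

The root steps of a minimal gallery spell a reduced word for $w$. So for minimal $\gamma$ we have, in the Bruhat order,
\begin{equation}\label{eq:tri}
b_\gamma\in\pm\Big(\prod_{\beta>0,\ s_\beta w<w}\beta^{-1}\Big)g_\gamma+\bigoplus_{v<w}D_v .
\end{equation}

\subsection{Uniqueness}

\begin{theorem}\label{thm:unique}
Any two chamber categories $\calE,\calE'$ are isomorphic, by an isomorphism that is the identity on objects and on $\hS$.
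\end{theorem}

\begin{proof}
\emph{Step 1.} Suppose that a gallery $\gamma$ crosses each matter wall $\mathsf h$ exactly $k_{\mathsf h}$ times, and let $\gamma_0$ be minimal with the same ends. We claim that
\begin{equation}\label{eq:straight}
g_\gamma\in\C^\times\prod_{\mathsf h}e_{\mathsf h}^{\lfloor k_{\mathsf h}/2\rfloor}\,g_{\gamma_0}.
\end{equation}
By induction, we may assume that $\gamma$ is a minimal gallery followed by one more step. If $\gamma$ is not minimal, that step crosses a wall for the second time. By (C3), we may replace the minimal part with a minimal gallery whose last step crosses this wall. The last two steps then cancel by (C1), which proves the claim.

\emph{Step 2.} Let $\mathcal G$ be the groupoid whose objects are the dominant chambers and whose morphism sets are all equal to $W_\Lambda$. A \emph{lift} of $w\colon C\to C'$ is a $\hQ$-linear map $\theta\colon D_w(C,C')\to D'_w(C,C')$ that sends $g_\gamma$ into $\C^\times g'_\gamma$ for minimal $\gamma$. Lifts are composed by
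\[
(\theta_1\theta_2)(g_1g_2)=\theta_1(g_1)\theta_2(g_2).
\]
The result is again a lift, since \eqref{eq:straight} holds in both categories. Thus lifts form a central extension $\widetilde{\mathcal G}$ of $\mathcal G$ by $\C^\times$. It contains the involutions $\hat s_C\colon s_C\mapsto s'_C$.

It suffices to find a splitting whose image contains all the $\hat s_C$. Such a splitting gives an isomorphism over $\hQ$ that sends $\partial$ to $\partial'$ and $\psi$ to a scalar multiple of $\psi'$. By (C2), it maps $\calE$ onto $\calE'$.

\emph{Step 3.} Let $s_C$ and $s_{C'}$ belong to simple roots $\alpha$ and $\alpha'$, and suppose that $w\alpha=\pm\alpha'$. We claim that conjugation by a lift of $w\colon C\to C'$ takes $\hat s_C$ to $\hat s_{C'}$.

Let $g=g_\gamma\in D_w(C,C')$ and write $gs_Cg^{-1}=us_{C'}$. Let $\epsilon$ be a $W_\Lambda$-invariant product of weights divisible by every $e_{\mathsf h}$. Then $g$ is invertible in $\calE[\epsilon^{-1}]$. So this category contains
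\[
\big(\pm g\partial_Cg^{-1}-\partial_{C'}\big)s_{C'}=\frac{1-u}{\alpha'} .
\]
By (C2) and \eqref{eq:tri}, this function lies in $\hS[\epsilon^{-1}]$. Since $\alpha'$ does not divide $\epsilon$, we get $u=1$ on $\ker\alpha'$. The same holds for the function $u'$ defined in $\calE'$. The conjugate of $\hat s_C$ is $(u'/u)\hat s_{C'}$, so $u'/u$ is a constant. Hence it equals $1$.

\emph{Step 4.} Fix an object $C_0$. Every reflection $t\in W_\Lambda$ is conjugate to a simple reflection, and every simple root wall supports a facet of a dominant chamber. By Step 3, transporting the elements $\hat s_C$ to $C_0$ gives a well-defined lift $\hat t$ of $t$. These lifts satisfy
\[
\hat t^{\,2}=1,\qquad \hat t\,\hat t'\,\hat t=\widehat{tt't}.
\]
These relations imply the Coxeter relations, so the lifts define a splitting at $C_0$. Extend it to $\mathcal G$ by choosing lifts of $1\colon C_0\to C$. By Step 3, its image contains every $\hat s_C$.
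\end{proof}

\subsection{The Coulomb side}

We locate $\nu\in\Lambda$ in the arrangement by its real part, which lies on no matter wall. Every chamber $C$ is an open cone, so it contains a point $\nu_C\in\Lambda$.

\begin{prop}\label{prop:coul}
The full subcategory of $\calW$ on the points $\nu_C$, for dominant $C$, is a chamber category. Every object of $\calW$ is isomorphic to one of these. If $\nu$ lies in the closure of a dominant $C$, then $\nu\cong\nu_C$.
\end{prop}

\begin{proof}
The elements of $W_\Lambda$ give isomorphisms $\nu\cong w\nu$. If no matter wall separates $\nu$ and $\nu'$, then $g_1$ is an isomorphism by \eqref{eq:norm} and \eqref{eq:locnorm}. This proves the last two assertions.

Call $g\in\hQ g_w$ \emph{normalized} if $\Nm(g)$ is a product of linear forms, up to a constant. Products of normalized elements are normalized. Two elements of $\hQ g_w$ with the same norm are proportional over $\C$. Since units of $\hS$ have square roots, each $g_w$ has a normalized unit multiple. Let $\psi_{C'C}$ be such a multiple of $g_1$. Its norm is $e_{\mathsf h}$.

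Now let $\ker\alpha$ support a facet of $C$, and put $H=\{\alpha=\alpha(\nu_C)\}$. No matter wall separates $\nu_C$ from $s_\alpha\nu_C$, so $\Nm(s_H)$ is a unit. Write it as $u^2$ with $u(0)=1$. From $s_H^2=1$ we get $u\,s_\alpha(u)=1$, and hence $u=1$ on $\ker\alpha$. So $s_C=u^{-1}s_H$ is normalized, $s_C^2=1$, and $\partial_C$ satisfies the residue condition. Comparing norms gives (C1) and (C3). It also shows that $g_\gamma$ is a unit multiple of $g_w$ for minimal $\gamma$.

For (C2), let $\sum_vc_vg_v$ be a morphism, and let $w$ be maximal with $c_w\ne0$. If $s_\beta w>w$, then $c_{s_\beta w}=0$. The residue condition then shows that $c_w$ has no pole along $\ker\beta$. Hence
\[
c_w\in\hS\prod_{\beta>0,\ s_\beta w<w}\beta^{-1}.
\]
By \eqref{eq:tri}, we can remove this term by subtracting a multiple of $b_{\gamma_w}$. Induction shows that the $b_{\gamma_w}$ span, and they are independent by \eqref{eq:tri}.
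\end{proof}

\section{Equivariant modules over the Weyl algebra}\label{sec:higgs}

In this section, we construct a second chamber category and prove the main theorem.

\subsection{Equivariant categories}

Let $\Weyl$ be the Weyl algebra of $\bfM_\Lambda$. The group $G_\Lambda$ acts on it, with a quantum moment map given by symmetrized quadratic elements. So $G_\Lambda$ acts strongly on the derived category $\scrC$ of $\Weyl$-modules, and each subgroup $K$ has an equivariant derived category $\scrC^K$. We use the following standard facts; see \cite{BL95,Ber17}.
\begin{itemize}
\item For connected $K$, the heart of $\scrC^K$ consists of the modules on which the moment map integrates to an action of $K$. It is closed under subquotients.
\item Forgetting equivariance for a unipotent radical is fully faithful.
\item For parabolic subgroups $P\subset P'$, the forgetful functor has a right adjoint $\Av_*$ and a left adjoint $\Av_*[2\dim P'/P]$. The endofunctor of $\scrC^P$ given by $\Av_*$ is convolution with the constant sheaf on $P'/P$.
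\end{itemize}
We put $\Ind_P^{P'}=\Av_*[\dim P'/P]$.

For a Lagrangian $L\subset\bfM_\Lambda$, let $\delta_L=\Weyl/\Weyl L$. This is a simple holonomic module. The Lie algebra of the stabilizer of $L$ acts on its generator by $\pm\frac12\tr_L$. For $T$-stable $L$, the class of $\tr_L$ modulo $2X^*(T)$ is independent of $L$. Taking $L=\bfN_i\cap\bfM_\Lambda$ shows that $\tr_L$ is even on all coroots. After replacing $G_\Lambda$ by a finite central cover, we may therefore assume that $\frac12\tr_L$ is a character of $T$. Then $\delta_L$ is equivariant for every parabolic subgroup containing $T$ and preserving $L$.

\begin{lemma}\label{lem:decomp}
Let $X$ be a simple holonomic $P$-equivariant module. Then $\Ind_P^{P'}X$ is a direct sum of shifts of simple holonomic modules. The shifts $b[j]$ and $b[-j]$ occur with the same multiplicity.
\end{lemma}

\begin{proof}
Choose any polarization $\Weyl=\mathcal D(N)$. The coaction sends $X$ to the twist of $\mathcal O_{P'}\boxtimes X$ by an automorphism of $\mathcal D(P'\times N)$. Automorphisms preserve simplicity. They also preserve holonomicity, which can be read off from the groups $\Ext^j(-,\mathcal D)$. So this twist descends to a simple holonomic $\mathcal D$-module on $P'/P\times N$. Its direct image to $N$ is the underlying complex of $\Ind_P^{P'}X$.

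We now use Mochizuki's theorem \cite{Moc11}: the direct image of a semisimple holonomic algebraic $\mathcal D$-module under a projective morphism has semisimple cohomology and satisfies hard Lefschetz. The Lefschetz operator is induced by an ample class in $H^2_P(\mathrm{pt})$, so it exists in $\scrC^{P'}$. Deligne's criterion \cite{Del68} then splits the complex in $\scrC^{P'}$.
\end{proof}

For Lagrangians $L,L'$, put $d(L,L')=\dim L/(L\cap L')$. Suppose that both are $T$-stable. There is a $T$-stable polarization in which $\delta_L$ is the delta module at $0$ and $\delta_{L'}$ is the delta module of a linear subspace of dimension $d(L,L')$. In this polarization $T$ acts geometrically, up to a twist by a character. Hence $\Ext_T^*(\delta_L,\delta_{L'})$ is free of rank one over $S=H^*_T(\mathrm{pt})$, with a generator in degree $d(L,L')$. The composite of the generators in the two directions is a nonzero multiple of the Euler class of $L/(L\cap L')$.

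\begin{lemma}\label{lem:mackey}
Let $L,L'$ be $B$-stable Lagrangians, and let $P\supset B$ be a parabolic subgroup with Weyl group $W_P$. Then $\Ext^*_P(\Ind_B^P\delta_L,\Ind_B^P\delta_{L'})$ has a filtration by $S$-bimodules, indexed by $W_P$. The subquotient for $w$ is free of rank one, the two actions of $S$ on it differ by $w$, and its generator has degree
\[
d(L',wL)-2\ell(w).
\]
\end{lemma}

\begin{proof}
By adjunction, the group is $\Ext^*_B(\delta_L,\Av_*\delta_{L'})[2\dim P/B]$. Filter the constant sheaf on $P/B$ by taking $!$-restrictions to the Bruhat cells. The cell of $w^{-1}$ has codimension $\dim P/B-\ell(w)$, and its stabilizer is an extension of $T$ by a unipotent group. So it contributes
\[
\Ext_T^*(\delta_{wL},\delta_{L'})[2\ell(w)],
\]
and the two actions of $S$ on this term differ by $w$. The connecting maps are bimodule maps between torsion-free modules with no twist in common. Hence they vanish.
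\end{proof}

\subsection{The Higgs side}

For a dominant chamber $C$, let $L(C)$ be the sum of the weight spaces of $\bfM_\Lambda$ whose weights are positive on $C$. This is a $B$-stable Lagrangian. Put
\[
\calP_C=\Ind_B^{G_\Lambda}\delta_{L(C)},\qquad E(C,C')=\Ext^*_{G_\Lambda}(\calP_C,\calP_{C'}).
\]

\begin{prop}\label{prop:higgs}
The completion $\hS\otimes_SE$ is a chamber category.
\end{prop}

\begin{proof}
Lemma~\ref{lem:mackey} gives the decomposition into lines $D_w$. Let $\psi_{C'C}$ be induced from the generator of
\[
\Ext^*_B(\delta_{L(C)},\delta_{L(C')})=\Ext^*_T(\delta_{L(C)},\delta_{L(C')}).
\]
It commutes with $S$, and $\psi_{CC'}\psi_{C'C}\in\C^\times e_{\mathsf h}$.

Suppose that $\ker\alpha$ supports a facet of $C$. A generic point of this facet lies on no matter wall, so $L(C)$ is stable under the minimal parabolic subgroup $P_\alpha$. By the projection formula, $\Ind_B^{P_\alpha}\delta_{L(C)}$ is the tensor product of $\delta_{L(C)}$ with $\Ind_B^{P_\alpha}\C$. The Ext algebra of the second factor is the nil-Hecke algebra of $s_\alpha$. This gives $\partial_C$ of degree $-2$ and $s_C=1-\alpha\partial_C$, and proves (C1).

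For a minimal gallery $\gamma$ from $C'$ to $wC$, the element $b_\gamma$ has degree $d(L(C'),wL(C))-2\ell(w)$. By (C1), $g_\gamma\ne0$. So the elements $b_{\gamma_w}$ are independent over $S$ by \eqref{eq:tri}. Their span has the same graded dimension as $E(C,C')$ by Lemma~\ref{lem:mackey}. This proves (C2).

Finally, expand $b_\gamma$ in a basis containing $b_{\gamma'}$. By \eqref{eq:tri}, we get $g_\gamma=cg_{\gamma'}$ with $c\in S$ of degree zero. This proves (C3).
\end{proof}

\subsection{The main theorem}

A dominant $\nu\in\Lambda$ lies in the closure of a unique dominant chamber $C$. We write $L(\nu)=L(C)$ and $\calP_\nu=\calP_C$. In the presence of a flavor torus, $\Lambda$ is a coset with fixed flavor component, and $G_\Lambda$ includes $F$.

\begin{theorem}\label{thm:main}
Assume \eqref{eq:T}, and assume that $G_\Lambda$ is connected. Let $\calP$ be the direct sum of the finitely many distinct complexes $\calP_\nu$, for dominant $\nu\in\Lambda$. The following hold for $\scrA$ and for $\scrA^F$.
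\begin{enumerate}
\item The category of Gelfand--Tsetlin modules with weights in $\Lambda$ is equivalent to the category of finite-dimensional $\Ext^*_{G_\Lambda}(\calP,\calP)$-modules on which the elements of $S$ of positive degree act nilpotently.
\item The complex $\calP$ is semisimple. Its simple summands $b$, taken up to shift, are in bijection with the simple modules $\bbL(b)$ of this category.
\item For dominant $\nu\in\Lambda$, the generalized $\Gamma$-weight space of $\bbL(b)$ has dimension
\[
\dim\bbL(b)_\nu=\frac1{|W_\nu|}\sum_j\,[\calP_\nu:b[j]].
\]
\end{enumerate}
\end{theorem}

\begin{proof}
By Propositions~\ref{prop:coul} and \ref{prop:higgs} and Theorem~\ref{thm:unique}, there are isomorphisms
\[
\calW(\nu,\nu')\cong\hS\otimes_S\Ext^*_{G_\Lambda}(\calP_\nu,\calP_{\nu'})
\]
compatible with composition. A monomial joining two weights with the same flavor component lies in $\bbF^F$. So the flavored case is obtained by passing to a full subcategory. There are finitely many isomorphism classes of objects, and all morphism spaces are finite over $\hS$. Thus (1) follows from Lemma~\ref{lem:DFO} and Morita equivalence.

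By Lemma~\ref{lem:decomp}, we have $\calP=\bigoplus_bb\otimes Y_b$ for graded vector spaces $Y_b$. We now argue as in \cite[\S8.6]{CG97}. The sum of the spaces $\Hom(Y_b,Y_{b'})\otimes\Ext^{>0}(b,b')$ is an ideal, with quotient $\bigoplus_b\End(Y_b)$. It is nilpotent modulo the central elements of $S^{W_\Lambda}$ of positive degree, because the quotient by these elements is finite-dimensional. So the simple modules are the $Y_b$. This proves (2).

The $\nu$-weight space of $S\otimes_\Gamma\bbL(b)$ is the part of $Y_b$ that comes from $\calP_\nu$. The completion of $S$ at $\nu$ is free of rank $|W_\nu|$ over the completion of $\Gamma$. This proves (3).
\end{proof}

\begin{remark}\label{rem:clifford}
Suppose that $G_\Lambda$ is disconnected. The residue conditions only link elements in the same coset of the reflection subgroup $W_\Lambda^\circ$. So $\calW$ is a crossed product of the subcategory spanned by $W^\circ_\Lambda$ with the finite group $W_\Lambda/W_\Lambda^\circ$. The proof above identifies this subcategory with the Ext category for $G_\Lambda^\circ$, and the simple $\calW$-modules are obtained from it by Clifford theory.
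\end{remark}

\section{Multiplicities for orthogonal Lie algebras}\label{sec:so}

In this section, we apply Theorem~\ref{thm:main} to $\so_n$, for $n\ge3$, and make it effective.

\subsection{The quiver}

Let $m_k=\lfloor k/2\rfloor$. The Harish-Chandra isomorphism identifies the center $Z_k$ of $U(\so_k)$ with the Weyl group invariants in variables $x_{k,1},\dots,x_{k,m_k}$, which we call \emph{row} $k$. The Gelfand--Tsetlin subalgebra $\Gamma_n$ is generated by $Z_2,\dots,Z_n$.

Let $V_k=\C^{2m_k}$, with an orthogonal form for even $k$ and a symplectic form for odd $k$. Let $K_k$ be $\SO(V_k)$ or $\Sp(V_k)$ accordingly. Choose a Borel subgroup $B_k\subset K_k$ and a $B_k$-stable Lagrangian $V_k^+$. We take
\[
G_{<n}=\prod_{k=2}^{n-1}K_k,\qquad \bfM_n=\bigoplus_{k=2}^{n-1}V_k\otimes V_{k+1},
\]
with flavor torus $F$ the maximal torus of $K_n$. The odd and the even vertices give $G_1$ and $G_2$. On each edge, we let
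\[
\bfN_1=V_{\rm odd}\otimes V_{\rm even}^+,\qquad \bfN_2=V_{\rm odd}^+\otimes V_{\rm even}.
\]
The weights are $\pm x_{k,i}\pm x_{k+1,j}$, so \eqref{eq:T} holds.

\begin{prop}\label{prop:real}
There is an isomorphism $U(\so_n)\otimes_{Z_n}\C[x_{n,\bullet}]\cong\scrA^F$ which is the identity on the variables of row $n$ and carries $\Gamma_n\otimes_{Z_n}\C[x_{n,\bullet}]$ onto $\Gamma$.
\end{prop}

This identification is suggested by \cite{GW09}. We use it only as a tool, and verify it in Section~\ref{sec:veri}. It shows that Theorem~\ref{thm:main} describes the simple Gelfand--Tsetlin $\so_n$-modules of any infinitesimal character. The group $G_\Lambda$ is connected unless some even row below row $n$ has both an entry in $\Z$ and an entry in $\half+\Z$.

We call a weight \emph{integral} if its rows lie alternately in $\Z^{m_k}$ and in $(\half+\Z)^{m_k}$. All weights of finite-dimensional modules are integral. In this case $G_\Lambda=G_{<n}\times F$ and $\bfM_\Lambda=\bfM_n$. We may take row $n$ to be dominant, so that $L(\nu)$ is also $B_n$-stable. Ext groups equivariant for $F$ and for $B_n$ agree.

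\subsection{A bilinear form}

Let $\bfB_n$ be the set of simple holonomic $G_{<n}\times B_n$-equivariant modules over the Weyl algebra of $\bfM_n$. Let $\mathsf K_n$ be the $\mathbb Q(q)$-vector space with basis $\bfB_n$. A semisimple complex has a class in $\mathsf K_n$, with $q$ recording the shift. Define a bilinear form on $\mathsf K_n$ by
\begin{equation}\label{eq:almost}
(b,b')=\sum_jq^j\dim\Ext^j(b,b')\in\delta_{bb'}+q\Z[[q]].
\end{equation}

A \emph{symbol} is a sequence $\bfL=(L_2,\dots,L_{n-1})$, where $L_k\subset V_k\otimes V_{k+1}$ is a Lagrangian stable under $B_k\times B_{k+1}$. The weights have multiplicity one, so a symbol is just a choice of one weight from each pair $\pm\xi$. We also write $\bfL$ for the class of the complex induced from $\delta_{\oplus L_k}$ to $G_{<n}$. Each dominant integral $\nu$ gives a symbol $\bfL(\nu)$, whose class is that of $\calP_\nu$. Write
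\[
\bfL=\sum_{b\in\bfB_n}m_{b,\bfL}(q)\,b .
\]
By Lemma~\ref{lem:decomp}, the coefficients are \emph{bar-invariant}, that is, invariant under $q\mapsto q^{-1}$. So Lemma~\ref{lem:mackey} gives the explicit formula
\begin{equation}\label{eq:form}
(\bfL,\bfL')=(1-q^2)^{-(m_2+\dots+m_n)}\sum_{w\in W}q^{\,d(\bfL',w\bfL)-2\ell(w)},
\end{equation}
where $W$ is the Weyl group of $G_{<n}$.

\subsection{The last edge}

Let $F_1\subset\dots\subset F_{m_n}=V_n^+$ be the $B_n$-stable flag. A \emph{type} is a subset $I\subset\{1,\dots,m_n\}$ with $r=|I|\le m_{n-1}$, together with a sign if $n-1$ is even and $r=m_{n-1}$.

Let $E_1\subset\dots\subset E_r\subset V_{n-1}$ be the $B_{n-1}$-stable isotropic flag with $\dim E_j=j$, and put $E_0=0$. The sign, if present, specifies the family of $E_r$. Let $P_I\subset K_{n-1}$ be the stabilizer of this flag. Let $W_I$ be its Weyl group, and put $\ell_I=\dim P_I/B_{n-1}$. Define
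\[
X=\Hom(V_n^+,V_{n-1}),\qquad
X_I=\{\varphi\in X:\varphi(F_i)\subset E_{|I\cap[1,i]|}\text{ for all }i\}.
\]
Let $L_I\subset T^*X=V_{n-1}\otimes V_n$ be the conormal space of $X_I$. It is stable under $P_I\times B_n$.

\begin{lemma}\label{lem:edge}
The set $\bfB_n$ consists of elements $b(I,b')$, indexed by a type $I$ and a $P_I$-equivariant $b'\in\bfB_{n-1}$. Moreover,
\[
\Ind_{P_I}^{K_{n-1}}(b'\boxtimes\delta_{L_I})
\]
is the direct sum of $b(I,b')$ and shifts of elements $b(J,b'')$ with $J<I$. Here $<$ is the closure order on the orbits described in the proof.
\end{lemma}

\begin{proof}
The Weyl algebra of the last edge is $\mathcal D(X)$. The group $K_{n-1}\times\mathrm{GL}(V_n^+)$ acts geometrically, up to a character. The Lie algebra of the unipotent radical of the stabilizer of $V_n^+$ acts by multiplication by the functions $\varphi\mapsto(\varphi u,\varphi v)$. So equivariance for this radical means that the module is supported on the maps with isotropic image.

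By Witt's theorem, the orbits $O_I$ of $K_{n-1}\times B_n$ on these maps are indexed by types. The set $I$ records where $\dim\varphi(F_i)$ jumps, and the sign records the family of the image. For $\varphi\in O_I\cap X_I$, the stabilizer of $\varphi$ in the product of $K_{n-1}$ with the Borel subgroup of $\mathrm{GL}(V_n^+)$ maps onto $P_I$, with connected kernel.

A simple equivariant module is the intermediate extension, in the direction of $X$, of its restriction to a unique orbit $O_I$. By equivariant descent, this restriction corresponds to a simple $P_I$-equivariant element $b'\in\bfB_{n-1}$. This defines $b(I,b')$ and proves the first assertion.

The map $K_{n-1}\times_{P_I}X_I\to\overline{O_I}$ is proper. It is an isomorphism over $O_I$, because $\varphi\in O_I$ determines the flag $E_\bullet$. The second assertion now follows from Lemma~\ref{lem:decomp}.
\end{proof}

\subsection{The algorithm}

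The set $\bfB_2$ has one element, the class of the empty symbol. Suppose that every $b'\in\bfB_{n-1}$ has been written as a $\mathbb Q(q)$-linear combination of symbols. Run through the types $I$ in increasing order, and do the following for each $b'$.
\begin{enumerate}
\item Let $(\,,)_I$ be the form \eqref{eq:form} for $n-1$, with $W$ replaced by $W\times W_I$. Discard $b'$ unless $(b',b')_I$ has a nonzero term of degree $-2\ell_I$.
\item Append $L_I$ to every symbol in the expression for $b'$, and divide by $\sum_{w\in W_I}q^{2\ell(w)-\ell_I}$. Call the result $u$.
\item Using \eqref{eq:form}, compute the orthogonal projection $\sum_bc_b\,b$ of $u$ onto the span of the elements $b=b(J,b'')$ with $J<I$. Let $a_b$ be the bar-invariant Laurent polynomial with $a_b-c_b\in q\Z[[q]]$. Output $u-\sum_ba_b\,b$.
\end{enumerate}

\begin{theorem}\label{thm:alg}
The outputs of this procedure are exactly the elements of $\bfB_n$, written as combinations of symbols. The polynomials $m_{b,\bfL}(q)$ are the unique solution of the linear system
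\[
(\bfL,b'')=\sum_{b\in\bfB_n}m_{b,\bfL}(q)\,(b,b'')\qquad(b''\in\bfB_n).
\]
Let $y$ be a dominant integral infinitesimal character of $\so_n$, regular or singular. The simple integral Gelfand--Tsetlin modules with infinitesimal character $y$ correspond to the elements $b\in\bfB_n$ such that $m_{b,\bfL(\nu)}\ne0$ for some dominant integral $\nu$ with row $n$ equal to $y$. For every such $\nu$,
\[
\dim\bbL(b)_\nu=\frac{m_{b,\bfL(\nu)}(1)}{|W_\nu|}.
\]
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:mackey} and linearity, $(b',b')_I$ is the graded dimension of the Ext algebra of $\Ind_{B_{n-1}}^{P_I}b'$. This complex is semisimple, with symmetric multiplicities, and lies in degrees $[-\ell_I,\ell_I]$. By adjunction, its cohomology in degree $-\ell_I$ is the largest $P_I$-equivariant submodule of $b'$. So step (1) keeps $b'$ if and only if it is $P_I$-equivariant.

For such $b'$, inducing $b'\boxtimes\delta_{L_I}$ from $B_{n-1}$ rather than from $P_I$ multiplies its class by the polynomial in step (2). So $u$ is the class of the complex in Lemma~\ref{lem:edge}. Thus
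\[
u=b(I,b')+\sum_ba_b'\,b,
\]
where $b$ runs over the elements of lower type and the $a'_b$ are bar-invariant Laurent polynomials. By \eqref{eq:almost}, the orthogonal projection of $b(I,b')$ onto these elements has coefficients in $q\Z[[q]]$. Hence $a'_b=a_b$, and the output is $b(I,b')$. By Lemma~\ref{lem:edge}, every element of $\bfB_n$ is obtained exactly once.

The Gram matrix of $\bfB_n$ is invertible by \eqref{eq:almost}, so the linear system has a unique solution. The remaining assertions follow from Theorem~\ref{thm:main} and Proposition~\ref{prop:real}.
\end{proof}

\begin{example}
Let $n=4$, and write $z$, $x$ and $(y_1,y_2)$ for the rows. The set $\bfB_3$ has three elements $\delta_+,\delta_0,\delta_-$, for the chambers $z>x$, $|z|<x$ and $z<-x$. Polarize $V_2\otimes V_3$ by an $\Sp(2)$-stable plane. Then $\delta_\pm$ are the delta modules of the origin and of the plane, and $\delta_0$ is that of a line. Only $\delta_\pm$ are $\Sp(2)$-equivariant, so $\bfB_4$ has $2+3+3=8$ elements.

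Put $b_\pm=b(\varnothing,\delta_\pm)$, and consider the region $0<x<y_2$. Inducing $\delta_0$ amounts to blowing up the plane, so
\[
[\calP_\nu]=b_++b_-\quad(|z|<x),\qquad [\calP_\nu]=(q+q^{-1})\,b_\pm\quad(\pm z>x).
\]
In this region, $\bbL(b_+)$ therefore has multiplicity $2$, $1$ or $0$ according as $z>x$, $|z|<x$ or $z<-x$. These are the multiplicities of the outer tensor product of a Verma module and a larger finite-dimensional module over $\so_4=\mathfrak{sl}_2\times\mathfrak{sl}_2$.
\end{example}

\section{Verification of the realization}\label{sec:veri}

This section proves Proposition~\ref{prop:real}. We write $\widetilde U=U(\so_n)\otimes_{Z_n}\C[x_{n,\bullet}]$, and use only the shifts in rows $k<n$.

\subsection{The Gelfand--Tsetlin formulas}

A \emph{signed variable} of row $k$ is one of the $\pm x_{k,j}$. For such a variable $a$, let $\varepsilon_a$ be the cocharacter that increases $a$ by $1$. Put
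\[
p_k(u)=\prod_j(u^2-x_{k,j}^2),\qquad
\eta_k(u)=\prod_j(u-x_{k-1,j})\prod_j(u-x_{k+1,j}),
\]
where row $1$ is empty. Let $r_a=\eta_k(a+\half)\,d^{(i)}_{\varepsilon_a}$, with $i=1$ for odd $k$ and $i=2$ for even $k$. Then $r_a=\pm r_{\varepsilon_a}$. By (D1) and (D2), we have $w(r_a)=r_{wa}$ for all $w\in W$. Define
\[
\begin{aligned}
\zeta_a&=\frac{a}{p_k'(a)}\,r_a,&\kappa_k&=0&&(k\text{ even}),\\
\zeta_a&=\frac{1}{(a+\half)\,p_k'(a)}\,r_a,&\kappa_k&=\frac{\eta_k(0)}{p_k(\half)}&&(k\text{ odd}).
\end{aligned}
\]
The element $X_k=\sum_a\zeta_a+\kappa_k$ is $W$-invariant. Up to scalars and elements of $\Gamma$, it is a minuscule monopole operator for even $k$, and a quasi-minuscule one as in \cite[Theorem 2.4]{SSX26} for odd $k$.

The product $\zeta_a\zeta_{-a}$ is a rational function. For $b\ne\pm a$, a computation in the first presentation gives $\zeta_a\zeta_b=\rho_{ab}\,\zeta_b\zeta_a$, where
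\begin{equation}\label{eq:rho}
\rho_{ab}=\frac{a-b-1}{a-b+1}\ \ (\text{same row}),\qquad
\rho_{ab}=\frac{a-b+\half}{a-b-\half}\ \ (\text{adjacent rows}),
\end{equation}
and $\rho_{ab}=1$ otherwise.

Let $J_k=\sqrt{-1}\,(E_{k+1,k}-E_{k,k+1})\in\so_n$. The formulas of \cite{GT50} (see also \cite{Mol06,Dis23}) can be stated as follows, after rescaling the orthonormal Gelfand--Tsetlin basis by roots of unity and changing the signs of some $J_k$. The element $J_1$ acts by $x_{2,1}$. For $k\ge2$, on patterns whose entries are far from each other and from $0$, the element $J_k$ acts by a symmetric matrix. Its diagonal entries are the values of $\kappa_k$. Its entry joining the patterns $x$ and $x+\varepsilon_a$ is the positive square root of $(\zeta_a\zeta_{-a})(x)$, and its other entries vanish.

These square roots satisfy the commutation relations given by \eqref{eq:rho}. Indeed, the squares of the two sides agree, and both sides are positive. The patterns in question are Zariski dense. Hence $J_1\mapsto x_{2,1}$ and $J_k\mapsto X_k$ define a homomorphism $\widetilde U\to\bbD_0^W$, which is the Harish-Chandra isomorphism on each $Z_k$.

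This homomorphism is injective. Every nonzero ideal of $U(\so_n)$ meets $Z_n$ \cite[4.2.2]{Dix}, so $\widetilde U$ becomes simple after tensoring with $\C(x_{n,\bullet})$.

We claim that $X_ke\in\bbF^F$. Along a linear root hyperplane, the poles are simple and $X_ke$ is invariant under left multiplication by the reflection, which gives the residue condition. The only other poles occur for odd $k$, along $H=\{a=-\half\}$. The polar part there is
\[
\frac{\eta_k(0)}{(a+\half)\,p_k'(a)}\,(s_H-1)\,e\in\mathfrak L_H .
\]
This proves the claim.

Let $\bbF_U\subset\bbF^F$ be the subalgebra generated by $\NH$ and $\widetilde Ue$. Then $e\,\bbF_Ue\cong\widetilde U$. It remains to prove that $\bbF_U=\bbF^F$.

\subsection{Freeness}

The following is the orthogonal analogue of a theorem of Ovsienko \cite{Ovs02}.

\begin{lemma}\label{lem:free}
The algebra $U(\so_n)$ is free over $\Gamma_n$. Hence $\bbF_U$ is a free left $S$-module.
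\end{lemma}

\begin{proof}
Let $\mathcal N_n$ be the set of $x\in\so_n^*$ whose restrictions $x_k\in\so_k^*$ are nilpotent for all $k$. We show by induction that $\mathcal N_n$ meets each nilpotent orbit $O$ in an isotropic subvariety. Let $Y\subset\mathcal N_n\cap O$ be smooth and irreducible. After shrinking $Y$, we may assume that $x_{n-1}$ lies in a fixed orbit $O'$.

The group $\SO_{n-1}$ has finitely many orbits on the product of the flag varieties of $\so_n$ and $\so_{n-1}$, since this pair is multiplicity free. So the zero fiber of its moment map on the cotangent bundle is isotropic. This fiber contains the preimage of $\{(x,-x_{n-1}):x\in Y\}$ under the two Springer maps. Over a nilpotent orbit, the canonical form on the Springer resolution is the pullback of the orbit's form. Hence the form of $O$ agrees on $Y$ with the pullback of the form of $O'$. The latter vanishes by induction.

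So $\dim\mathcal N_n$ is at most the number of positive roots, which is $\dim\so_n-\sum_{k=2}^nm_k$. The symbols of the generators of $\Gamma_n$ therefore form a regular sequence, and $\C[\so_n^*]$ is free over them. Lifting a basis proves the first assertion. The second follows from the Morita isomorphism
\[
\bbF_U\cong S\otimes_\Gamma\widetilde U\otimes_\Gamma e\,\NH ,
\]
since $e\,\NH$ is free over $\Gamma$.
\end{proof}

\subsection{Comparison in codimension one}

For odd $k$, let $s_a$ be the reflection $a\mapsto-a$, and put
\[
\tau_a=\frac{r_as_a-\eta_k(0)}{a+\half}.
\]

\begin{lemma}\label{lem:gens}
The algebra $\bbF_U$ contains all the elements $r_a$ and $\tau_a$.
\end{lemma}

\begin{proof}
Let $k$ be odd. Taking the commutator with $\sum_jx_{k,j}^2$ multiplies $\zeta_b$ by $-(2b+1)$ and kills $\kappa_k$. So $S\widetilde U$ contains $\sum_bf(b)\zeta_b+f(-\half)\kappa_k$ for all $f\in S[u]$. Taking $f=p_k(u)/(u-a)$ gives $\tau_ae\in\bbF_U$. Now $\tau_aS\subset S\tau_a+S$ and $1\in Se\,\NH$. Hence $\tau_a\in\bbF_U$, and therefore $r_a\in\bbF_U$.

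Let $k$ be even. The commutators with $\sum_jx_{k,j}^2$ and with $\prod_jx_{k,j}$ multiply $\zeta_b$ by $-(2b+1)$ and by $-\prod_jx_{k,j}/b$. Over $S$, these two functions of $b$ generate the equivariant cohomology of the quadric in $\mathbb P(V_k)$, viewed as a ring of functions on its fixed points $b$. The class of the fixed point $a$ equals $\pm p_k'(a)/2a$ at $a$ and vanishes at the other points. Hence $r_ae\in\bbF_U$. Since $r_aS=Sr_a$, we get $r_a\in\bbF_U$ as before.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:real}]
A free $S$-module is the intersection of its localizations at prime divisors. By Lemma~\ref{lem:free}, it therefore suffices to show that $\mathcal O_H\bbF_U=\mathfrak L_H$ for every prime divisor $H$.

Consider a product of elements $r_a$ along a lattice path with total displacement $\lambda$. It equals $f\,r_\lambda$, where $f$ is, up to a constant, a product of forms $a-b-c$ with $a,b$ in adjacent rows and $c\in\half+\Z$. By \eqref{eq:norm}, such a form divides $f$ only if the path crosses the corresponding level of $a-b$ at least twice. For one given level we can avoid this, by first taking the steps that move away from it. So $\mathcal O_H\bbF_U$ contains all monomials. This settles the case where $H$ is not an affine root hyperplane.

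Every affine root hyperplane $H$ is a translate of a linear one, or of $\{a=-\half\}$ with $a$ in an odd row. The algebra $\bbF_U$ contains an element with a nonzero pole along each of these, namely a divided difference operator or $\tau_a$. Multiply this element on both sides by products of the $r_a$ and by elements of $W$. For every monomial $g$, we obtain an element of $\bbF_U$ that is supported on $g$ and $s_Hg$ and has a nonzero pole along $H$. Together with the monomials, these elements span $\mathfrak L_H$.
\end{proof}

\end{document}
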